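\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\title[Random-cluster model on a regular matroid]{Estimating the random-cluster
partition function of a regular matroid for $1\le q\le2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\Zt{\widetilde{Z}}
\def\GF{\mathbb{F}_2}
\def\Ex{\mathbb{E}}
\def\bgamma{\boldsymbol\gamma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\rk}{rk}
\let\epsilon=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
Goldberg and Jerrum gave a fully polynomial randomised approximation scheme (FPRAS)
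for the ferromagnetic Ising model on a regular matroid, that is, for the
multivariate Tutte polynomial at $q=2$ with non-negative weights. We extend their
theorem to the whole interval $1\le q\le 2$. It cannot be extended to any $q>2$
unless \#BIS has an FPRAS. The algorithm is based on Glauber dynamics, whose
spectral gap on an $m$-element regular matroid we show to be at least $m^{-29/4}$.
We also enlarge the class of matroids. The FPRAS applies to binary matroids that
exclude any one of $F_7$, $F_7^*$, $M(K_{3,3})$ and $M^*(K_{3,3})$ as a minor, and
to their perturbations of logarithmic rank. For unrestricted binary matroids we show
that the problem is \#BIS-hard for every rational $q\in(1,2]$.
\end{abstract}

\maketitle

\section{Introduction}

The random-cluster model is usually defined on the edge sets of a graph, but its
definition uses only the rank function of the cycle matroid. Let $\calM$ be any
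matroid, with ground set~$E$ and rank function~$r$. Given $q>0$ and non-negative
weights $\bgamma=\{\gamma_e:e\in E\}$, put $\gamma_A=\prod_{e\in A}\gamma_e$ and
\begin{equation}\label{eq:Z}
\Zt(\calM;q,\bgamma)=\sum_{A\subseteq E}\gamma_A\,q^{-r(A)},\qquad
\mu(A)=\frac{\gamma_A\,q^{-r(A)}}{\Zt(\calM;q,\bgamma)}.
\end{equation}
Then $\mu$ is the \emph{random-cluster measure}, and its partition function $\Zt$ is
the multivariate Tutte polynomial. For a graph and an integer~$q$ it is, up to a
simple factor, the partition function of the ferromagnetic $q$-state Potts model. The
case $q=2$ is the Ising model.

We are interested in approximating~$\Zt$. A \emph{fully polynomial randomised
approximation scheme} (FPRAS) receives an instance and a tolerance
$\epsilon\in(0,1)$. In time polynomial in the input length and in $\epsilon^{-1}$, it
returns a number which, with probability at least~$3/4$, is within a factor
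$e^{\pm\epsilon}$ of the true value.

For $0<q\le1$, Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV} gave an FPRAS for
every matroid. For $q>2$, Goldberg and Jerrum~\cite{GJpotts} showed that an FPRAS
even for graphs would yield one for \#BIS, the problem of counting independent sets
in a bipartite graph. At $q=2$, Jerrum and Sinclair~\cite{JS} gave an FPRAS for
graphs, whereas the problem for binary matroids is \#BIS-hard~\cite{GJbinary}. Our
starting point is the theorem of Goldberg and Jerrum~\cite{GJ} that there is an FPRAS
for regular matroids at $q=2$. We prove it for all the remaining values of~$q$.

\begin{theorem}\label{thm:main}
The value $\Zt(\calM;q,\bgamma)$ has an FPRAS when the input consists of a binary
matrix representing a regular matroid~$\calM$, a rational $q\in[1,2]$, and
non-negative rational weights~$\bgamma$.
\end{theorem}

Thus, assuming that \#BIS has no FPRAS, the ferromagnetic Tutte polynomial of a
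regular matroid can be approximated at a rational $q>0$ if and only if $q\le2$.

The algorithm samples from $\mu$ by \emph{Glauber dynamics}, a step of which chooses
$e\in E$ uniformly and resamples its membership of~$A$ given $A-e$. For graphs at
$q=2$, rapid mixing of this chain is due to Guo and Jerrum~\cite{GuoJ}, who also
raised the question of $1<q<2$. A much better bound at $q=2$ was recently found by
Feng, Guo and Zhang~\cite{FGZ}. Our analysis applies well beyond regular matroids. In
the following statement, ``distance'' is a measure of perturbation: adding a matrix
of rank~$k$ to a representation moves a matroid by at most~$2k$. (Definitions are in
Section~\ref{sec:matroid}.) Theorem~\ref{thm:main} is the case $s=t=0$.

\begin{theorem}\label{thm:gap}
Let $\calM_0$ be a binary matroid on $m\ge1$ elements, each of whose internally
4-connected minors is within distance~$t$ of a regular matroid. Let $\calM$ be a
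binary matroid within distance~$s$ of~$\calM_0$. For all $q\in[1,2]$ and all positive
weights, Glauber dynamics on $\calM$ has spectral gap at least
$$2^{-s}\,m^{-4t-29/4}.$$
The FPRAS of Theorem~\ref{thm:main} extends to every class of such matroids with
$t=O(1)$ and $s=O(\log m)$. It needs only a matrix representing~$\calM$.
\end{theorem}

\begin{corollary}\label{cor:minors}
Let $\calN$ be one of $F_7$, $F_7^*$, $M(K_{3,3})$ and $M^*(K_{3,3})$.
Theorem~\ref{thm:main} holds for the binary matroids with no $\calN$-minor, and for
the binary matroids within distance $O(\log m)$ of these.
\end{corollary}

Even at $q=2$ this goes beyond~\cite{GJ}. It includes, for example, all even-cycle
and even-cut matroids, which lie within distance one of graphic and cographic
matroids. Some restriction on the matroid is needed throughout the interval, as we
show in the appendix. The case $q=2$ of the next result is from~\cite{GJbinary}.

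\begin{proposition}\label{prop:hard}
Fix a rational $q\in(1,2]$. If $\Zt(\calM;q,\bgamma)$ has an FPRAS for all binary
matroids and all non-negative rational weights, then \#BIS has an FPRAS.
\end{proposition}

One would like an FPRAS for every proper minor-closed class of binary matroids. We do
not prove this. The structure theorem announced by Geelen, Gerards and
Whittle~\cite{GGW} involves vortices as well as perturbations, and our argument does
not treat vortices.

As in~\cite{GJ}, we rely on Seymour's decomposition theorem. There, the small side of
a 3-sum is replaced by a weighted triangle. This works because at $q=2$ the
``signature'' of the small side has only three degrees of freedom up to scaling. For
$1<q<2$ it has four, and that reduction to graphs is no longer available. We therefore
keep the small sides, regard them as hyperedges with three terminals, and study
networks of such hyperedges directly. All we need to know about a signature is one
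quadratic inequality, which is preserved by duality.

The main step, Lemma~\ref{lem:key}, bounds the covariance of an increasing function
with a connection event in such a network. Its constant does not depend on the size
of the network. Each level of a balanced decomposition therefore costs only a constant
factor, and there are logarithmically many levels. A bounded perturbation at each
level costs a further constant factor. The decomposition appears only in the
analysis, and the algorithm never computes it.

Several ideas come from earlier work. The route to rapid mixing through the
covariance of an increasing function with one fixed observable is that of Feng, Guo
and Zhang~\cite{FGZ}, whose proof uses even subgraphs and is specific to $q=2$. Our
induction is modelled on the backbone expansion of Ising
correlations~\cite{Aizenman}. Wu and Yang~\cite{WY} also use an induction on the
edges at a root vertex for $1<q<2$, to prove a different inequality. Balanced
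star-shaped forms of Seymour's decomposition were used by Aprile and
Fiorini~\cite{AF}.

\section{Matroid preliminaries}\label{sec:matroid}

We follow Oxley~\cite{Oxley}. From now on all matroids are binary, and subsets of~$E$
are identified with vectors in $\GF^E$. The \emph{circuit space} $\calC(\calM)$ is the
kernel of a representing matrix. Every subspace of $\GF^E$ is the circuit space of
exactly one binary matroid, and
\begin{equation}\label{eq:rank}
r(A)=|A|-\dim\{C\in\calC(\calM):C\subseteq A\}.
\end{equation}
Deleting a set replaces $\calC(\calM)$ by its preimage under a coordinate inclusion.
Contracting a set replaces it by its image under a coordinate projection. Duality
replaces it by its orthogonal complement. A matroid is \emph{regular} if it has a
representation over every field; this class is closed under minors and duality. We
write $\langle X\rangle$ for the span of a set~$X$ of vectors.

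The \emph{distance} between subspaces $\calC$ and $\calC'$ is
$\dim(\calC+\calC')-\dim(\calC\cap\calC')$. It is the least number of steps from one
to the other, where a step passes to a subspace or superspace whose dimension differs
by one. The distance between two matroids on the same ground set is the distance
between their circuit spaces (compare~\cite{GGW}). By considering one step at a time,
we see that distance is preserved by taking orthogonal complements, and is not
increased by taking images or preimages under a linear map. In particular, it is
preserved by duality and is not increased by taking corresponding minors. Similarly,
(\ref{eq:rank}) shows that the rank functions of two matroids at distance~$d$ satisfy
\begin{equation}\label{eq:osc}
\max_A\big(r(A)-r'(A)\big)-\min_A\big(r(A)-r'(A)\big)\le d.
\end{equation}

A partition $(P,Q)$ of the ground set is a \emph{$k$-separation} if $|P|,|Q|\ge k$ and
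$r(P)+r(Q)-r(P\cup Q)<k$. A matroid is \emph{3-connected} if it has no 1- or
2-separation. It is \emph{internally 4-connected} if, in addition, it has no
3-separation with $|P|,|Q|\ge4$. These notions are invariant under duality. We use
Seymour's work~\cite{Seymour} in the following form.

\begin{theorem}[Seymour]\label{thm:Seymour}\leavevmode
\begin{enumerate}
\item[(a)] An internally 4-connected regular matroid is graphic, cographic, or
isomorphic to the rank-5 matroid $R_{10}$.
\item[(b)] Let $\calN$ be a simple binary matroid, given as a set of non-zero vectors,
that is not internally 4-connected. Then it has a partition $(P,Q)$ such that
$W=\langle P\rangle\cap\langle Q\rangle$ has dimension at most~$2$,
$|P|,|Q|>|W-0|$, and both $P\cup(W-0)$ and $Q\cup(W-0)$ are isomorphic to minors
of~$\calN$.
\end{enumerate}
\end{theorem}

Part~(a) is \cite[(14.3)]{Seymour}. Part~(b) expresses the fact that the summands of
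a 1-sum, a 2-sum, or a 3-connected 3-sum are isomorphic to minors of the
sum~\cite[(2.6), (2.9), (4.1)]{Seymour}.

\section{Tutte polynomial and decomposition}\label{sec:decomp}

Fix $q\in[1,2]$. Elements of weight zero can be deleted, so we assume that all weights
are positive. We need to perform many 1-, 2- and 3-sums on one central matroid
simultaneously, and the following definition is convenient for this.

\begin{definition}
An \emph{assembly} consists of a vector space $U$ over $\GF$ and finitely many
\emph{parts} $(E_i,W_i,L_i)$. The $E_i$ are disjoint non-empty finite sets, $W_i$ is a
subspace of~$U$ of dimension at most~2, and $L_i$ is a subspace of
$\GF^{E_i}\times W_i$. It is an assembly \emph{of} the matroid on $E=\bigcup_iE_i$
with circuit space
$$\Big\{(z_i)_i:\text{there are $w_i$ with $(z_i,w_i)\in L_i$ for all $i$ and }
\textstyle\sum_iw_i=0\Big\}.$$
Its \emph{core} is the simple matroid on the set of vectors $\bigcup_i(W_i-0)$. It is
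\emph{balanced} if $|E_i|\le|E|/2$ for all~$i$.
\end{definition}

A matroid with at least two elements has a balanced assembly whose core is its
simplification. Indeed, if $e$ is represented by the vector~$v_e$, we may take the
parts $(\{e\},\langle v_e\rangle,\langle(1,v_e)\rangle)$.

Suppose that $I$ is a non-empty set of parts, and that $W$ is a subspace of dimension
at most~2 containing $(\sum_{i\in I}W_i)\cap(\sum_{i\notin I}W_i)$. To \emph{merge $I$
along~$W$} is to replace these parts by the single part $(\bigcup_{i\in I}E_i,W,L)$,
where $L$ consists of the pairs $((z_i)_{i\in I},\sum_{i\in I}w_i)$ with
$(z_i,w_i)\in L_i$ and $\sum_{i\in I}w_i\in W$. The result is an assembly of the same
matroid.

\begin{lemma}\label{lem:reduce}
Suppose that $\calM$ has a balanced assembly with core~$\calN$. Then it has a balanced
assembly whose core is internally 4-connected and isomorphic to a minor of~$\calN$.
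Moreover, if the new core has rank greater than~$2$, then no two parts have the same
two-dimensional space~$W_i$.
\end{lemma}

\begin{proof}
Among balanced assemblies of $\calM$ whose core is isomorphic to a minor of~$\calN$,
choose one with the fewest core elements and, subject to that, the fewest parts.

Suppose that its core is not internally 4-connected, and take $P$, $Q$ and $W$ from
Theorem~\ref{thm:Seymour}(b). Each $W_i$ lies in $\langle P\rangle$ or in
$\langle Q\rangle$, since a two-dimensional space is spanned by any two of its three
non-zero vectors. Partition the parts into $I_P$ and $I_Q$ accordingly. Both sets are
non-empty because $|P|,|Q|>|W-0|$. By symmetry, assume that the parts in $I_P$ contain
at most half of~$E$, and merge $I_P$ along~$W$. A vector of $P$ that lies in
$\langle Q\rangle$ belongs to~$W$, so the new core is contained in $Q\cup(W-0)$. This
contradicts minimality.

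Now suppose that $\dim W=2$ and that $I=\{i:W_i=W\}$ has at least two members. These
parts contain more than half of~$E$, since otherwise merging them along~$W$ would
reduce the number of parts. Merging all the other parts (if any) along $W$ therefore
gives a balanced assembly with core $W-0$. By minimality, the chosen core is $W-0$,
which has rank~2.
\end{proof}

Next we describe $\mu$ in terms of an assembly. For $A\subseteq E$ put
$A_i=A\cap E_i$. The \emph{state} of part~$i$ is the subspace
$$F_i=F_i(A_i)=\{w\in W_i:(z,w)\in L_i\text{ for some }z\subseteq A_i\},$$
which is an increasing function of~$A_i$.

\begin{lemma}\label{lem:product}
There are positive functions $\omega_i$ such that
\begin{equation}\label{eq:product}
\mu(A)\propto q^{-\dim\sum_iF_i}\prod_i\omega_i(A_i).
\end{equation}
Let $b_i(F)$ be the sum of $\omega_i(A_i)$ over the sets $A_i$ with state~$F$. If
$W_i=\{0,p,p',p''\}$ has dimension~$2$, then
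\begin{equation}\label{eq:b}
b_i(0)\,b_i(W_i)\ge b_i(\langle p\rangle)
\big(b_i(\langle p'\rangle)+b_i(\langle p''\rangle)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $L_i(A_i)=\{(z,w)\in L_i:z\subseteq A_i\}$, and let $n_i(A_i)$ be its dimension.
The members of $\prod_iL_i(A_i)$ with $\sum_iw_i=0$ form a space of dimension
$\sum_in_i(A_i)-\dim\sum_iF_i$. Forgetting the $w_i$ maps this space onto
$\{C\in\calC(\calM):C\subseteq A\}$, with a kernel that does not depend on~$A$.
By~(\ref{eq:rank}), we obtain (\ref{eq:product}) with
$\omega_i(A_i)=\gamma_{A_i}q^{n_i(A_i)-|A_i|}$.

We have $L_i(X)\cap L_i(Y)=L_i(X\cap Y)$ and $L_i(X)+L_i(Y)\subseteq L_i(X\cup Y)$.
Hence $n_i$ is supermodular and
$\omega_i(X\cup Y)\,\omega_i(X\cap Y)\ge\omega_i(X)\,\omega_i(Y)$. By the FKG
inequality~\cite{FKG}, increasing events are positively correlated under the measure
proportional to~$\omega_i$. For the events ``$p\in F_i$'' and ``$p'\in F_i$ or
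$p''\in F_i$'', this is~(\ref{eq:b}).
\end{proof}

The use of FKG to constrain the small side of a 3-sum follows~\cite{GJ}. The last
lemma of this section transfers a perturbation of the core to the whole matroid.

\begin{lemma}\label{lem:perturb}
Suppose that $\calM$ has at least two elements, and that each of its internally
4-connected minors is within distance~$t$ of a regular matroid. Then $\calM$ is within
distance $4t$ of a matroid that has a balanced assembly with a regular core.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reduce}, $\calM$ has a balanced assembly whose core is isomorphic to
an internally 4-connected minor of~$\calM$. Let $P$ be the ground set of the core and
$\calC$ its circuit space. Let $\calC_0$ be the circuit space of a regular matroid
within distance~$t$ of the core. Let $\mathcal T\subseteq\calC$ be the span of the
triangles $W_i-0$ with $\dim W_i=2$.

Since $\dim(\calC_0+\mathcal T)\le\dim\calC_0+t$, some set of at most $t$ of these
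triangles spans $\mathcal T$ modulo~$\calC_0$. Let $X$ be their union and put
$\calC_1=\calC_0+\GF^X$. This is the circuit space of a regular matroid, obtained by
contracting $X$ and restoring its elements as loops. It contains~$\mathcal T$, and its
distance from $\calC$ is at most $t+|X|\le4t$.

Let $\mathcal D$ be any space with $\mathcal T\subseteq\mathcal D\subseteq\GF^P$. Send
$0$ to~$0$, and send each $p\in P$ to the class of $\{p\}$ in $\GF^P/\mathcal D$. This
map is linear on each~$W_i$. Applying it to the $W_i$ and to the second coordinates of
the~$L_i$ gives a balanced assembly of some matroid $\calM[\mathcal D]$. Its core is
the simplification of the matroid with circuit space~$\mathcal D$, and
$\calM[\calC]=\calM$. The circuit space of $\calM[\mathcal D]$ is obtained from
$\mathcal D/\mathcal T$ by taking the preimage under a fixed linear map
$\prod_iL_i\to\GF^P/\mathcal T$, and then the image under the projection
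$\prod_iL_i\to\GF^E$. So $\calM[\calC_1]$ is within distance $4t$ of~$\calM$.
\end{proof}

\section{Signatures}\label{sec:sig}

In this section we prove a variance inequality for the states of an assembly whose
core is graphic or cographic. We first put the two cases into a common form.

For a set $T$ with $|T|\le3$, let $\Pi(T)$ be the lattice of partitions of~$T$, with
coarser partitions larger. For $\tau\in\Pi(T)$, let $\rk\tau$ be $|T|$ minus the number
of blocks. Since $|T|\le3$,
\begin{equation}\label{eq:modular}
\rk(\tau\vee\pi)+\rk(\tau\wedge\pi)=\rk\tau+\rk\pi.
\end{equation}
When $|T|=3$ the lattice consists of a least element~$\hat0$, three atoms, and a
greatest element~$\hat1$.

\begin{definition}
A \emph{signature} on $T$ is a non-negative function $a$ on $\Pi(T)$, not identically
zero, such that if $|T|=3$ then
\begin{equation}\label{eq:star}
a(\hat0)\,a(\hat1)\ge a(\tau_1)\big(a(\tau_2)+a(\tau_3)\big)
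\end{equation}
for every ordering $\tau_1,\tau_2,\tau_3$ of the atoms. A \emph{network} consists of a
finite vertex set~$V$ and finitely many \emph{hyperedges}~$i$, each with a set
$T_i\subseteq V$ of at most three \emph{terminals} and a signature $a_i$ on~$T_i$.
\end{definition}

A configuration $\sigma$ assigns a state $\sigma_i\in\Pi(T_i)$ to each hyperedge, and
configurations are ordered coordinatewise. The $\sigma_i$ generate an equivalence
relation $\sim$ on~$V$, which we call \emph{connection}. Let $\kappa(\sigma)$ be its
number of classes. The measure of the network is
$$\nu(\sigma)\propto q^{\kappa(\sigma)}\prod_ia_i(\sigma_i)\,q^{\rk\sigma_i}.$$
Condition~(\ref{eq:star}) is unaffected by multiplying $a(\tau)$ by $c^{\rk\tau}$ with
$c>0$, or by exchanging $\hat0$ and~$\hat1$.

\begin{lemma}\label{lem:network}
Consider an assembly as in the conclusion of Lemma~\ref{lem:reduce}, whose core
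$\calN$ is graphic or cographic and has rank at least~$6$. After relabelling the
subspaces of each $W_i$ by partitions, the law of $(F_i)_i$ under $\mu$ is the measure
of a network.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:product}, this law is proportional to
$q^{-\dim\sum_iF_i}\prod_ib_i(F_i)$.

Suppose that $\calN$ is the cycle matroid of a graph with vertex set~$V$. Then $W_i-0$
is empty, an edge or a triangle. Let $T_i$ be its vertex set, and let $\sigma_i$ be the
partition of $T_i$ generated by the edges in~$F_i$. We have $\rk\sigma_i=\dim F_i$ and
$\dim\sum_iF_i=|V|-\kappa(\sigma)$, so the claim follows from~(\ref{eq:b}).

Suppose instead that $\calN=M^*(H)$ with $H$ connected. As $\calN$ is 3-connected and
has rank at least~6, the graph $H$ is simple and has at least eight edges. A triangle
of $\calN$ is a three-edge cut of~$H$ with both sides connected. If both sides
contained an edge, we could share the three cut edges between the sides so as to split
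$H$ into two connected subgraphs, each with at least four edges. They would have at
most three common vertices, contrary to internal 4-connectivity. So if $\dim W_i=2$
then $W_i-0$ is the set of edges at a vertex~$c_i$ of degree three. These
\emph{centres} are distinct, because the two-dimensional spaces $W_i$ are distinct.

Replace each edge $p$ of $H$ by a path having one edge $p^{(i)}$ for each part~$i$ with
$p\in W_i$. Order the path so that $p^{(i)}$ is incident with $c_i$ whenever
$\dim W_i=2$, and call the resulting graph~$H'$. Then $M^*(H')$ is $\calN$ with each
element replaced by parallel copies. Put $B=\{p^{(i)}:p\in F_i-0\}$, and let
$\kappa(H'-B)$ be the number of components of $H'-B$. The rank formula for a dual
matroid gives
$$\dim\textstyle\sum_iF_i=|B|+1-\kappa(H'-B).$$
Let $V$ consist of the vertices of $H'$ other than the centres, and let $T_i$ be the
set of vertices in $V$ incident with an edge of part~$i$. Let $\sigma_i$ be the
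partition of $T_i$ generated by the edges of part~$i$ that are not in~$B$. Then
$F_i\mapsto\sigma_i$ is an order-reversing bijection. The centre $c_i$ is isolated in
$H'-B$ exactly when $\dim F_i=2$, and in that case part~$i$ contributes three edges
to~$B$. Hence
$$\dim\textstyle\sum_iF_i=\sum_i\dim F_i+1-\kappa(\sigma).$$
The claim follows from (\ref{eq:b}) and the two invariances of~(\ref{eq:star}).
\end{proof}

Call a network \emph{positive} if its signatures take only positive values. We write
$\Ex$ for expectation under~$\nu$, and $\Ex_i$ for conditional expectation given all
states except~$\sigma_i$. The indicator of a statement $S$ is~$[S]$. A measure is
\emph{associated} if any two increasing functions have non-negative covariance.

\begin{lemma}\label{lem:assoc}
Consider a positive network.
\begin{enumerate}
\item[(a)] If the hyperedges other than $i$ connect $T_i$ according to the
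partition~$\pi$, then the conditional law of $\sigma_i$ is
$a_i^\pi(\tau)\propto a_i(\tau)q^{\rk(\tau\wedge\pi)}$. This law is associated, and it
is stochastically increasing in~$\pi$.
\item[(b)] Each $\Ex_i$ maps increasing functions to increasing functions, and $\nu$
is associated.
\end{enumerate}
\end{lemma}

\begin{proof}
The state $\tau$ lowers the number of classes by $\rk(\tau\vee\pi)-\rk\pi$, so the
formula follows from~(\ref{eq:modular}). Association is automatic when $|T_i|\le2$, so
let $|T_i|=3$. The factor $q^{\rk(\tau\wedge\pi)}$ multiplies the left side of
(\ref{eq:star}) by $q^{\rk\pi}$, and the right side by no more. So $a_i^\pi$
satisfies~(\ref{eq:star}). Two up-sets $X$ and $Y$ are positively correlated if
$$\Pr(X\cap Y)\Pr(X^c\cap Y^c)\ge\Pr(X-Y)\Pr(Y-X).$$
This is trivial when one contains the other. Otherwise both contain~$\hat1$, neither
contains~$\hat0$, and $X-Y$ and $Y-X$ are disjoint sets of atoms, so it follows
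from~(\ref{eq:star}).

If $\pi'$ arises from $\pi$ by joining the distinct blocks of $x$ and~$y$, then
(\ref{eq:modular}) gives
\begin{equation}\label{eq:tilt}
a_i^{\pi'}(\tau)\propto a_i^\pi(\tau)\,
q^{[x\text{ and }y\text{ share a block of }\tau\vee\pi]}.
\end{equation}
The last factor is increasing in $\tau$, so $a_i^{\pi'}$ dominates~$a_i^\pi$. This
proves~(a), and it follows that $\Ex_i$ preserves monotonicity.

We finish with an argument of Harris~\cite{Harris}. For increasing $f$ and $g$,
part~(a) gives $\Ex_i(fg)\ge(\Ex_if)(\Ex_ig)$. If $P$ is the product of all
the~$\Ex_i$, then by induction $P^n(fg)\ge(P^nf)(P^ng)$. Letting $n\to\infty$ gives
$\Ex(fg)\ge\Ex f\,\Ex g$.
\end{proof}

\subsection{Detaching a terminal}

A \emph{separation event for} a vertex $u$ is an event of the form
$$D=\{y\not\sim z\text{ for all }(y,z)\in J\},$$
where $J$ is a set of ordered pairs of vertices such that $(y,u)\in J$ whenever
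$(y,z)\in J$. We allow $J=\emptyset$, which gives the \emph{trivial} event. Separation
events for $u$ are decreasing, and they are closed under intersection.

Fix a positive network, a hyperedge~$j$ and a terminal $x\in T_j$. Scale $a=a_j$ to be
a probability distribution. Write $\sigma=(\tau,\xi)$ with $\tau=\sigma_j$. Let
$\nu^-$, $\Ex^-$ and $\sim^-$ refer to the network with $j$ removed, whose
configuration is~$\xi$. Let $\pi=\pi(\xi)$ be the partition of $T_j$ given
by~$\sim^-$. Let $\tau'$ be $\tau$ with $x$ moved to a block of its own, and let
$\sim'$ denote connection in $(\tau',\xi)$. For suitable normalising constants $Y$
and~$Y'$, we have
$$\nu(\tau,\xi)=\frac{a(\tau)\nu^-(\xi)q^{\rk(\tau\wedge\pi)}}{Y},
\quad\text{and we define}\quad
\nu'(\tau,\xi)=\frac{a(\tau)\nu^-(\xi)q^{\rk(\tau'\wedge\pi)}}{Y'}.$$
Write $\Ex'$ for expectation under~$\nu'$. The following identity says that a
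connection from $x$ either avoids entering $j$ at~$x$, or passes through $j$ and
continues from another terminal. It is here that $q\le2$ is essential.

\begin{lemma}\label{lem:identity}
For $\tau\in\Pi(T_j)$ and $u\in T_j-x$ there are functions $\Theta_{\tau,u}$ of~$\xi$,
with values in $[0,1]$, such that for every function $g$ and every $w\in V$,
\begin{equation}\label{eq:identity}
Y\,\Ex\big(g\,[x\sim w]\big)=Y'\,\Ex'\big(g\,[x\sim'w]\big)
+\sum_{\tau,u}a(\tau)\,\Ex^-\big(g(\tau,\cdot)\,\Theta_{\tau,u}\,[u\sim^-w]\big).
\end{equation}
Each $\Theta_{\tau,u}$ is a non-negative linear combination of indicators of separation
events for~$u$ in the network with $j$ removed.
\end{lemma}

\begin{proof}
It is enough to arrange that, for all $\tau$, $\xi$ and~$w$,
\begin{equation}\label{eq:pointwise}
q^{\rk(\tau\wedge\pi)}[x\sim w]=q^{\rk(\tau'\wedge\pi)}[x\sim'w]
+\sum_u\Theta_{\tau,u}[u\sim^-w].
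\end{equation}
Let $\equiv$ be any equivalence relation, and obtain $\equiv^+$ from it by joining the
classes of $x$ and~$y$. Checking the cases $x\equiv y$ and $x\not\equiv y$, we find that
\begin{equation}\label{eq:edge}
q^{[x\equiv y]}[x\equiv^+w]=[x\equiv w]
+\big((q-1)+(2-q)[x\not\equiv y]\big)[y\equiv w].
\end{equation}
For a vertex $v$ and a set $S$ of vertices, put
$$\theta(v;S)=(q-1)+(2-q)[v\not\sim^-v'\text{ for all }v'\in S].$$
All functions $\Theta_{\tau,u}$ not specified below are zero.

If $x$ is alone in its block of~$\tau$, then $\tau'=\tau$ and (\ref{eq:pointwise}) is
trivial. If the block is $\{x,y\}$, then (\ref{eq:pointwise}) is (\ref{eq:edge}) for
the relation~$\sim^-$, with $\Theta_{\tau,y}=\theta(x;\{y\})$.

Finally, suppose that the block is $\{x,y,z\}$. Then
$\rk(\tau'\wedge\pi)=[y\sim^-z]$ and $\rk(\tau\wedge\pi)=[y\sim^-z]+[x\sim'y]$. By
(\ref{eq:edge}) for~$\sim'$, the left side of (\ref{eq:pointwise}) equals
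$$q^{[y\sim^-z]}[x\sim'w]+\theta(x;\{y,z\})\,q^{[y\sim^-z]}[y\sim'w].$$
By (\ref{eq:edge}) for $\sim^-$ and the pair $y,z$,
$$q^{[y\sim^-z]}[y\sim'w]=[y\sim^-w]+\theta(y;\{z\})[z\sim^-w].$$
So we may take $\Theta_{\tau,y}=\theta(x;\{y,z\})$ and
$\Theta_{\tau,z}=\theta(x;\{y,z\})\,\theta(y;\{z\})$. Since $q-1$ and $2-q$ are
non-negative and sum to one, all these functions have the stated form.
\end{proof}

\begin{lemma}\label{lem:key}
In a positive network, let $f$ be an increasing function, and for each hyperedge $i$
let $h_i$ be any function that does not depend on~$\sigma_i$. If $x,v\in V$ and $D$ is
a separation event for~$x$, then
\begin{equation}\label{eq:key}
\Cov\big(f,\,[D]\,[x\sim v]\big)\le
2\sum_i\sum_{w\in T_i}\Ex\big(|f-h_i|\,[D]\,[x\sim w]\big).
\end{equation}
\end{lemma}

\begin{proof}
Define the size of a network to be $\sum_i|T_i|$. The following two steps prove the
lemma by induction on the size.

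\smallskip\noindent
\emph{Step 1. If \eqref{eq:key} holds for trivial $D$ in all positive networks of size
at most~$n$, then it holds for all $D$ in these networks.}

Let $S$ be the set of first coordinates of the pairs defining~$D$, and let $K$ be the
set of vertices connected to~$S$. Let $\mathcal F$ record $K$ and the restriction
$\alpha_i$ of each $\sigma_i$ to $T_i\cap K$. Then $\mathcal F$ determines whether $D$
holds, and $x\notin K$ on~$D$.

Given $\mathcal F$, each $\sigma_i$ is the disjoint union of $\alpha_i$ and an arbitrary
partition $\tau_i$ of $T_i-K$. The law of $(\tau_i)_i$ is the measure of a network on
$V-K$ with signatures $\tau_i\mapsto a_i(\alpha_i\sqcup\tau_i)$. These are indeed
signatures, since a hyperedge that still has three terminals is unchanged. If
$|T_i\cap K|\le1$ there is only one possible~$\alpha_i$, and otherwise there is only
one possible~$\tau_i$. So this law depends only on~$K$. Call it~$\nu_K$. It is also the
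law obtained from $\nu$ by conditioning every vertex of $K$ to be isolated, that is,
connected to no other vertex.

The law of total covariance gives
\begin{equation}\label{eq:total}
\Cov\big(f,[D][x\sim v]\big)
=\Ex\big([D]\Cov(f,[x\sim v]\mid\mathcal F)\big)+\Cov(f,\psi),
\end{equation}
where $\psi=[D]\,\nu_K(x\sim v)$, taken to be zero if $v\in K$. By the hypothesis
applied to~$\nu_K$, the first term on the right of (\ref{eq:total}) is at most the
right side of~(\ref{eq:key}).

If $K\subseteq K'$, then $\nu_{K'}$ is obtained by conditioning $\nu_K$ on the
decreasing event that all vertices of $K'-K$ are isolated. Since $\nu_K$ is associated,
$\nu_{K'}(x\sim v)\le\nu_K(x\sim v)$ whenever $x,v\notin K'$. Now $K$ is increasing
in~$\sigma$ and $D$ is decreasing, so $\psi$ is decreasing. Hence $\Cov(f,\psi)\le0$,
which completes Step~1.

\smallskip\noindent
\emph{Step 2. If \eqref{eq:key} holds in all positive networks of size less than~$n$,
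then it holds for trivial $D$ in those of size~$n$.}

If $x$ is not a terminal, then $[x\sim v]$ is constant and there is nothing to prove.
Otherwise choose $j$ with $x\in T_j$, and use the notation of
Lemma~\ref{lem:identity}. Put $m_\tau=\Ex^-f(\tau,\cdot)$ and
$\bar m=\sum_\tau a(\tau)m_\tau$. We claim that
\begin{equation}\label{eq:means}
\bar m\le\Ex f\qquad\text{and}\qquad\Ex'f\le\Ex f.
\end{equation}
The function $\rk(\tau\wedge\pi)$ is increasing in $(\tau,\xi)$. So is
$\rk(\tau\wedge\pi)-\rk(\tau'\wedge\pi)$, because it is the indicator that $x\sim'y$ for
some $y\ne x$ in the block of $\tau$ containing~$x$. Thus $a\times\nu^-$ and $\nu'$
both have decreasing densities with respect to~$\nu$, and (\ref{eq:means}) follows from
association.

Apply (\ref{eq:identity}) with $g=f-\Ex f$ and $w=v$. The left side is
$Y\Cov(f,[x\sim v])$. We bound the terms on the right in turn.

Under $\nu'$, the pair $(\tau',\xi)$ is distributed as the configuration of a positive
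network of size $n-1$, in which $j$ has terminal set $T_j-x$. Given this pair, $\tau$
has the law $a(\cdot\mid\tau')$. Let $\hat f$ and $\hat h_i$ be the conditional
expectations of $f$ and $h_i$ under $\nu'$ given $(\tau',\xi)$. Then $\hat h_i$ does not
depend on the state of~$i$, and $\hat f$ is increasing in~$\xi$. The function $\hat f$
is also increasing in~$\tau'$: there are at most two values of~$\tau'$, the larger
corresponds to an up-set of $\Pi(T_j)$, and $a$ is associated. Using (\ref{eq:means}),
then the hypothesis for $\hat f$ and~$\hat h_i$, and then Jensen's inequality, we get
\begin{equation}\label{eq:first}
\begin{split}
\Ex'\big((f-\Ex f)[x\sim'v]\big)&\le\Ex'\big((\hat f-\Ex'\hat f)[x\sim'v]\big)\\
&\le2\sum_{(i,w)\ne(j,x)}\Ex'\big(|f-h_i|\,[x\sim'w]\big).
\end{split}
\end{equation}
Here and below, sums over $(i,w)$ are restricted to $w\in T_i$.

For the remaining terms, write $f-\Ex f=(f-m_\tau)+(m_\tau-\Ex f)$. Apply the hypothesis
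in the network without~$j$ to each separation event occurring in~$\Theta_{\tau,u}$.
Using (\ref{eq:means}) and $0\le\Theta_{\tau,u}\le1$, we get
\begin{multline}\label{eq:second}
\Ex^-\big((f(\tau,\cdot)-\Ex f)\,\Theta_{\tau,u}[u\sim^-v]\big)\\
\le(m_\tau-\bar m)^++2\sum_{(i,w)\ne(j,x)}
\Ex^-\big(|f-h_i|(\tau,\cdot)\,\Theta_{\tau,u}[u\sim^-w]\big).
\end{multline}
The terms with $i=j$ do not arise from the hypothesis, but they are non-negative and so
may be included.

Substitute (\ref{eq:first}) and (\ref{eq:second}) into~(\ref{eq:identity}). For each
pair $(i,w)$, the resulting terms recombine by (\ref{eq:identity}) with $g=|f-h_i|$.
There are at most two choices of~$u$, so
\begin{equation}\label{eq:recombined}
Y\Cov(f,[x\sim v])\le2Y\sum_{(i,w)\ne(j,x)}\Ex\big(|f-h_i|\,[x\sim w]\big)
+2\sum_\tau a(\tau)(m_\tau-\bar m)^+.
\end{equation}
Finally, $h_j$ does not depend on~$\tau$, and $a(\tau)\nu^-(\xi)\le Y\nu(\tau,\xi)$.
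Hence
$$2\sum_\tau a(\tau)(m_\tau-\bar m)^+=\sum_\tau a(\tau)|m_\tau-\bar m|
\le2\sum_\tau a(\tau)\,|m_\tau-\Ex^-h_j|\le2Y\,\Ex|f-h_j|.$$
This is exactly the term $(i,w)=(j,x)$ missing from the first sum
in~(\ref{eq:recombined}), so (\ref{eq:key}) follows.
\end{proof}

\subsection{A variance inequality}

Put $\calE_i(f)=\Ex(f-\Ex_if)^2$. This is the minimum of $\Ex(f-h)^2$ over functions $h$
that do not depend on~$\sigma_i$. The freedom to choose the $p_i$ below is what will
let us handle parts of very different sizes.

\begin{lemma}\label{lem:poincare}
In any network, let $p_i$ be positive numbers with $\sum_ip_i=1$. Then every function
$f$ satisfies $\Var f\le37\sum_ip_i^{-1}\calE_i(f)$.
\end{lemma}

\begin{proof}
Both sides are continuous in the signatures. If we add $\delta$ to $a(\hat0)$ and
$a(\hat1)$ and add $\delta^3$ to the other values, then (\ref{eq:star}) is preserved for
small $\delta>0$. So we may assume that the network is positive. We may also assume
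that it has more than one configuration.

The operator $\mathcal L=\sum_ip_i^{-1}(1-\Ex_i)$ is self-adjoint and positive
semidefinite on $L^2(\nu)$, and its kernel consists of the constants. We must show that
its least positive eigenvalue $\lambda$ is at least $1/37$.

As in~\cite{Nacu}, there is an increasing eigenfunction for~$\lambda$. Indeed,
indicators of up-sets span all functions, so some increasing $g$ has a non-zero
component $f$ in the $\lambda$-eigenspace. Then
$f=\lim_{n\to\infty}e^{\lambda n}(e^{-n\mathcal L}g-\Ex g)$. The operator
$e^{-n\mathcal L}$ is a non-negative combination of products of the~$\Ex_i$, so $f$ is
increasing by Lemma~\ref{lem:assoc}.

Put $\phi_i=\rk\sigma_i$, $I_i=\Ex\big((f-\Ex_if)\phi_i\big)$ and $I=\sum_iI_i$. With the
other states fixed, $\phi_i-[f>\Ex_if]$ is increasing in~$\sigma_i$, because $\phi_i$ is
integer-valued and strictly increasing. By Lemma~\ref{lem:assoc}(a),
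$$\Ex|f-\Ex_if|=2\,\Ex\big((f-\Ex_if)[f>\Ex_if]\big)\le2I_i.$$
In particular $I>0$. Lemma~\ref{lem:key} with $h_i=\Ex_if$ now gives
$\Cov(f,[x\sim y])\le12I$ for all $x$ and~$y$. So if $\chi_j$ is the number of connected
unordered pairs of distinct terminals of~$j$, then $\Cov(f,\chi_j)\le36I$.

We claim that $\Ex_j\chi_j-\Ex_j\phi_j$ is increasing. It is a function of the partition
$\pi$ of $T_j$ induced by the other hyperedges. Let $\pi'$ arise from $\pi$ by joining
the distinct blocks of $x$ and~$y$, and let $\alpha$ be the probability of $x\sim y$
given~$\pi$. On passing from $\pi$ to~$\pi'$, the mean of $\chi_j$ rises by at least
$1-\alpha$: the pair $x,y$ contributes exactly this amount, and no other pair becomes
less likely to be connected. By (\ref{eq:tilt}) and $0\le\phi_j\le2$, the mean of
$\phi_j$ rises by
$$\frac{(q-1)\Cov(\phi_j,[x\sim y]\mid\pi)}{1+(q-1)\alpha}
\le\frac{2(q-1)\alpha(1-\alpha)}{1+(q-1)\alpha}\le1-\alpha.$$
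This proves the claim.

Using association of $\nu$, and then association of the conditional laws, we obtain
$$\Cov(f,\phi_j)=I_j+\Cov(f,\Ex_j\phi_j)\le I_j+\Cov(f,\Ex_j\chi_j)
\le I_j+\Cov(f,\chi_j)\le37I.$$
On the other hand, $\phi_j$ depends only on~$\sigma_j$, so
$\lambda\Cov(f,\phi_j)=\Ex(\phi_j\mathcal Lf)=I_j/p_j$. Thus $I_j\le37\lambda p_jI$.
Summing over $j$ gives $\lambda\ge1/37$.
\end{proof}

\section{The algorithm}\label{sec:alg}

We return to the measure $\mu$ of~(\ref{eq:Z}). For $X\subseteq E$, let $\calE_X(f)$ be
the expected conditional variance of $f$ given $A-X$. Equivalently, it is the minimum of
$\Ex(f-h)^2$ over functions $h$ of $A-X$. The spectral gap of Glauber dynamics is
$1/(m\varrho)$, where $m=|E|$ and $\varrho$ is the least constant such that
\begin{equation}\label{eq:rho}
\Var f\le\varrho\sum_{e\in E}\calE_{\{e\}}(f)\quad\text{for all }f.
\end{equation}

We use two standard facts. The first is the Efron--Stein inequality~\cite{ES}: if the
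sets $E_i$ partition~$E$ and the $A\cap E_i$ are independent, then
$\Var f\le\sum_i\calE_{E_i}(f)$. The second is the \emph{comparison principle} of Holley
and Stroock~\cite{HS}. Suppose that $\max(\mu/\mu')\le R\min(\mu/\mu')$. Then an
inequality $\Var f\le\sum_ic_i\calE_{X_i}(f)$ for $\mu'$, with $c_i\ge0$, implies the
same inequality for $\mu$ with coefficients~$Rc_i$. This holds because every term is a
minimum of expectations of squares. By~(\ref{eq:osc}), it applies with $R=2^d$ to two
matroids at distance~$d$ that carry the same weights.

\begin{lemma}\label{lem:blocks}
If $\calM$ has a balanced assembly with a regular core, then $E$ has a partition into
non-empty sets $E_i$ of size at most $m/2$ such that, for all~$f$,
$$\Var f\le38\sum_i\frac m{|E_i|}\,\calE_{E_i}(f).$$
\end{lemma}

\begin{proof}
Take the assembly provided by Lemma~\ref{lem:reduce}. If its core has rank at most~5,
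then (\ref{eq:product}) lets us compare $\mu$ with a product measure, with
$R=q^5\le32$. The Efron--Stein inequality then gives the result.

Otherwise the core is graphic or cographic, by Theorem~\ref{thm:Seymour}(a). By
Lemma~\ref{lem:network}, the law of $F=(F_i)_i$ is the measure of a network.
By~(\ref{eq:product}), the $A_i$ are independent given~$F$, and the conditional law of
$A_i$ depends only on~$F_i$. Let $h_i=\Ex(f\mid A-E_i)$. The Efron--Stein inequality,
applied conditionally on~$F$, gives
$$\Ex\Var(f\mid F)\le\sum_i\Ex(f-h_i)^2=\sum_i\calE_{E_i}(f).$$
Let $\hat f=\Ex(f\mid F)$ and $\hat h_i=\Ex(h_i\mid F)$. Then $\hat h_i$ does not depend
on~$F_i$, so
$$\calE_i(\hat f)\le\Ex(\hat f-\hat h_i)^2\le\calE_{E_i}(f).$$
Apply Lemma~\ref{lem:poincare} to $\hat f$ with $p_i=|E_i|/m$, and use
$\Var f=\Var\hat f+\Ex\Var(f\mid F)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gap} and~\ref{thm:main}]
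First let $s=0$, and put $\beta=4t+25/4$. We prove by induction on $m$ that
(\ref{eq:rho}) holds with $\varrho=m^\beta$. This is clear for $m=1$. For $m\ge2$,
Lemmas \ref{lem:perturb} and~\ref{lem:blocks} and the comparison principle give a
partition of $E$ into sets of size at most $m/2$ such that
$$\Var f\le38\cdot2^{4t}\sum_i\frac m{|E_i|}\,\calE_{E_i}(f).$$
Given $A-E_i$, the law of $A_i$ is the random-cluster measure of a minor of $\calM$ with
ground set~$E_i$. The hypothesis of the theorem passes to minors, so by induction
$\calE_{E_i}(f)\le|E_i|^\beta\sum_{e\in E_i}\calE_{\{e\}}(f)$. Since $38<2^{21/4}$, we
have
$$38\cdot2^{4t}\,m\,(m/2)^{\beta-1}\le m^\beta,$$
and the induction is complete. For general $s$, the comparison principle contributes a
further factor~$2^s$. So the gap is at least $1/G$, where $G=2^sm^{4t+29/4}$. The same
bound holds for every non-empty minor of~$\calM$, since it is within distance $s$ of
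the corresponding minor of~$\calM_0$.

When a step of the dynamics chooses~$e$, it includes $e$ with probability
$\gamma_e/(1+\gamma_e)$ if $e$ is spanned by $A-e$, and with probability
$\gamma_e/(q+\gamma_e)$ otherwise. Gaussian elimination decides which case applies.
Start the chain at $A_0=\{e:\gamma_e\ge1\}$. This set maximises~$\gamma_A$, so
$\mu(A_0)\ge4^{-m}$. The transition operator is an average of orthogonal projections,
so it has no negative eigenvalues. After $n$ steps the total variation distance from
$\mu$ is therefore at most $\mu(A_0)^{-1/2}e^{-n/G}\le2^me^{-n/G}$.

We turn samples into an estimate by the usual self-reduction~\cite{JVV}. Process the
elements in turn. For the current element~$e$, estimate the probability of $e\in A$ in
the current minor to within $\epsilon/(10m)$, with failure probability at most $1/(4m)$.
By Hoeffding's inequality, it suffices to take $O(m^2\epsilon^{-2}\log2m)$ independent
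runs, each with total variation error at most $\epsilon/(20m)$. Of the outcomes $e\in A$
and $e\notin A$, choose one whose estimate is at least $1/2$, and contract or delete $e$
accordingly.

Let $A^*$ be the set of contracted elements. With probability at least~$3/4$, every
chosen estimate is within a factor $e^{\pm\epsilon/m}$ of the true conditional
probability. Their product $\hat\mu$ is then within a factor $e^{\pm\epsilon}$ of
$\mu(A^*)$, and we return $\gamma_{A^*}q^{-r(A^*)}/\hat\mu$. The total number of steps is
$O(Gm^4\epsilon^{-2})$, up to logarithmic factors in $m$ and~$\epsilon^{-1}$. This is
polynomial when $t=O(1)$ and $s=O(\log m)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minors}]
A 3-connected binary matroid with no $F_7^*$-minor is regular or isomorphic
to~$F_7$~\cite{Seymour}. Mayhew, Royle and Whittle~\cite{MRW} proved that an internally
4-connected binary matroid with no $M(K_{3,3})$-minor is cographic, or is a
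single-element extension of the bond matroid of a cubic or quartic M\"obius ladder, or
is one of eighteen sporadic matroids. A single-element extension of a regular matroid is
within distance one of a regular matroid, namely the one in which the new element is a
coloop. Each of the finitely many exceptions is within bounded distance of a free
matroid. So Theorem~\ref{thm:gap} applies in both cases, with an absolute constant~$t$.
The other two cases follow by duality.
\end{proof}

\section{Appendix}

Here we prove Proposition~\ref{prop:hard}. As in~\cite{GJpotts}, we simulate a large
hyperedge by a gadget with two phases of equal weight. Random binary vectors were used
for a related purpose at $q=2$ in~\cite{GJbinary}. Implied constants may depend on~$q$.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Consider a bipartite graph with sides $X$ and~$Y$, having $n$ vertices and $N$
independent sets. Fix a positive integer $d$ with $1+1/d<q$. Define positive rationals
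$c_1,\dots,c_d$ by
$$\frac{q+c_j}{1+c_j}=\frac{d+j}{d+j-1}.$$
The product of these ratios is~2. Put $c=q^{-d}\prod_j(1+c_j)$.

Let $U$ be a vector space over $\GF$ with basis $B=\{b_{y,j}:y\in Y,\ 1\le j\le d\}$, and
give $b_{y,j}$ the weight~$c_j$. For $x\in X$, let $U_x$ be the span of the $b_{y,j}$
with $y$ adjacent to~$x$. For a subspace $F$ of~$U$, put
$$\Phi(F)=\sum_{A\subseteq B}\gamma_A\,q^{-\dim(F+\langle A\rangle)},
\qquad\text{so that}\quad\Phi(F)\le\Phi(0)=(2c)^{|Y|}.$$
If $F=\sum_{x\in S}U_x$, then $\Phi(F)$ factorises. The vector $b_{y,j}$ contributes
$(1+c_j)/q$ if $y$ has a neighbour in~$S$, and $(q+c_j)/q$ otherwise. Hence
\begin{equation}\label{eq:BIS}
\sum_{S\subseteq X}\Phi\Big(\sum_{x\in S}U_x\Big)=c^{|Y|}N.
\end{equation}

For each $x\in X$, take a new space $V_x$ of dimension~$k$. Choose $2k$ vectors
independently and uniformly from $U_x\oplus V_x$. Give $k$ of them the weight~1 and the
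others the weight~$q$. Let $\calM$ be the matroid represented by all these vectors
together with~$B$.

For a subset $A$ of the vectors chosen for~$x$, let $\ell(A)$ be the rank of its
projection to~$V_x$, and let $F(A)=\langle A\rangle\cap U_x$. Put $H=(2+2/q)^k$ and
$$w_x(F)=H^{-1}\sum_{A:F(A)=F}\gamma_A\,q^{-\ell(A)}.$$
Computing ranks by projecting to $\bigoplus_xV_x$, we find that
\begin{equation}\label{eq:gadgets}
\Zt(\calM;q,\bgamma)=H^{|X|}\sum_{(F_x)}\Phi\Big(\sum_xF_x\Big)\prod_xw_x(F_x).
\end{equation}
Let $w_x^*$ be the sum of unit masses at the subspaces $0$ and~$U_x$. We claim that the
expectation of $\|w_x-w_x^*\|_1$ is at most $2^{O(n)}e^{-\Omega(k)}$.

Both $P_0(A)=\gamma_Aq^{-|A|}/H$ and $P_1(A)=\gamma_Aq^{-k}/H$ are product probability
measures. The mean of $|A|$ is $(1-\eta)k$ under $P_0$ and $(1+\eta)k$ under~$P_1$, where
$\eta=(q-1)/(2q+2)>0$. For $|A|\le k$, put $P(A)=P_0(A)$ and $F^*(A)=0$. For $|A|>k$, put
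$P(A)=P_1(A)$ and $F^*(A)=U_x$. By Hoeffding's inequality, the image of $P$ under $F^*$
is within $e^{-\Omega(k)}$ of~$w_x^*$. Its distance from $w_x$ is at most
\begin{equation}\label{eq:error}
\sum_AP(A)\Big(q^{\delta(A)}-1+2\,[F(A)\ne F^*(A)]\Big),
\end{equation}
where $\delta(A)=\min(|A|,k)-\ell(A)$.

Fix $A$ and put $g=\big||A|-k\big|$. The projection of $A$ is a uniformly random
$k\times|A|$ matrix. The number $2^{\delta(A)}-1$ counts the non-zero dependencies among
its columns if $|A|\le k$, and among its rows otherwise. Since $q\le2$, the expectation of
$q^{\delta(A)}-1$ is therefore at most~$2^{-g}$. The same count shows that
$F(A)\ne F^*(A)$ has probability at most $2^{dn-g}$. Indeed, this event requires the
projection to be dependent if $|A|\le k$, and requires $A$ not to span $U_x\oplus V_x$
otherwise. Under each of $P_0$ and~$P_1$, we have $g\ge\eta k/2$ except with probability
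$e^{-\Omega(k)}$. So (\ref{eq:error}) has expectation at most $2^{O(n)}e^{-\Omega(k)}$,
which proves the claim.

By Markov's inequality, there is $k=O(n+\log\epsilon^{-1})$ such that, with probability at
least $9/10$, we have $\|w_x-w_x^*\|_1\le8^{-n}\epsilon/10$ for all~$x$. Replace the $w_x$
by the $w_x^*$ in~(\ref{eq:gadgets}), one at a time, and use~(\ref{eq:BIS}). This gives
$$\Big|H^{-|X|}c^{-|Y|}\Zt(\calM;q,\bgamma)-N\Big|
\le|X|\,3^{|X|}2^{|Y|}8^{-n}\epsilon/10\le\epsilon/10.$$
Since $N\ge1$, an FPRAS for $\Zt$, run with tolerance $\epsilon/2$ and with its success
probability amplified to $9/10$, yields an FPRAS for~$N$.
\end{proof}

\end{document}
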